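\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mov}{\operatorname{Mov}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Cent}{\operatorname{C}}
\newcommand{\bg}{\mathbf{g}}
\numberwithin{equation}{section}

\begin{document}

\title[Conjugation in affine Artin groups]{The conjugacy problem in affine Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the conjugacy problem in every Artin group $A$ of affine type. More generally, for finite tuples $\bg,\bg'$ in $A$, we describe the coconjugation set $\{y\in A\mid y\bg y^{-1}=\bg'\}$ by means of a computable finite graph. It follows that conjugators have at most exponential length when chosen shortest, and that centralizers of finite subsets are finitely generated, computable, and undistorted. The proof is uniform across types. It uses the Garside group of McCammond and Sulway, which has infinitely many simple elements, so that Garside's own method does not give a finite search. From the fix-sets of these simple elements we construct analogues of the annular subsurface projections for mapping class groups, and we prove a bounded image theorem for them. This supplies the missing finiteness.
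\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Conjugacy in Coxeter groups is by now well understood. Carter~\cite{Carter} classified the conjugacy classes of finite Weyl groups, and Krammer~\cite{Krammer} solved the conjugacy problem in every Coxeter group of finite rank. Minimal length elements of conjugacy classes were described by Geck and Pfeiffer~\cite{GP}, He and Nie~\cite{HN}, and Marquis~\cite{Marquis}. For affine Coxeter groups, Mili\'cevi\'c, Schwer, and Thomas~\cite{MST} used move-sets and fix-sets to determine all conjugators between any two elements, and Santos Rego and Schwer~\cite{SRS} deduced that conjugator length grows linearly.

Much less is known for the Artin groups which lie above these Coxeter groups. Garside~\cite{Garside} solved the conjugacy problem for braid groups, and in 1972 Brieskorn and Saito~\cite{BS} and Deligne~\cite{Deligne} extended his solution to all spherical types. For the affine types, even the word problem stayed open in general until the work of McCammond and Sulway~\cite{MS}. Their methods, which also underlie the proof of the affine $K(\pi,1)$ conjecture by Paolini and Salvetti~\cite{PS}, leave the conjugacy problem unresolved.

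In this paper we solve the conjugacy problem in all affine Artin groups. Let $A$ be the Artin group of an irreducible affine Coxeter system, and write $|\cdot|_A$ for word length in its standard generators. Following the terminology of~\cite{MST}, the \emph{coconjugation set} of two tuples $\bg=(g_1,\dots,g_r)$ and $\bg'=(g_1',\dots,g_r')$ in $A$ is
\[
\Cent(\bg,\bg')=\{y\in A\mid yg_iy^{-1}=g_i'\text{ for }1\le i\le r\}.
\]
We determine all of these sets, including the centralizers $\Cent(\bg,\bg)$.

\subsection{Finite description of (co)conjugation}

Our main theorem says that conjugation by any element can be carried out one letter at a time, without ever passing through long conjugates.

\begin{thm}\label{thm:main}
Let $A$ be an irreducible affine Artin group. There is a constant $C\geq 1$ such that every $x\in A$ is represented by a word in the standard generators and their inverses, of length at most $C|x|_A$, with the following property. For every prefix $p$ of this word and every $g\in A$,
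\[
|p^{-1}gp|_A\le C\max\{|g|_A,\ |x^{-1}gx|_A\}.
\]
\end{thm}

\noindent The word does not depend on $g$, so the theorem applies to tuples. Given $\bg$ and $\bg'$, let $\Gamma(\bg,\bg')$ be the finite graph whose vertices are the tuples $\mathbf h=(h_1,\dots,h_r)$ with $|h_i|_A\le C\max\{|g_i|_A,|g_i'|_A\}$ for all $i$. For each standard generator or inverse generator $s$, it has an edge labeled $s$ from $\mathbf h$ to $s^{-1}\mathbf hs$ whenever both are vertices.

\begin{corollary}\label{cor:main}
Let $A$ be an irreducible affine Artin group, and let $\bg,\bg'\in A^r$.
\begin{enumerate}
\item The set $\Cent(\bg,\bg')$ consists exactly of the elements spelled by paths from $\bg'$ to $\bg$ in $\Gamma(\bg,\bg')$.
\item The conjugacy problem and the simultaneous conjugacy problem in $A$ are solvable.
\item If $\Cent(\bg,\bg')$ is nonempty, then it contains an element of length at most $B^{L}$, where $L=\sum_i(|g_i|_A+|g_i'|_A)$ and $B$ depends only on $A$.
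\item The centralizer $\Cent(\bg,\bg)$ is finitely generated and undistorted in $A$, and a finite generating set can be computed from $\bg$.
\end{enumerate}
\end{corollary}

\begin{rmk}
Conjugacy in a direct product is decided factor by factor. Together with~\cite{BS,Deligne}, Corollary~\ref{cor:main} therefore solves the conjugacy problem in every Artin group whose irreducible components are spherical or affine. We do not claim that the exponential bound is optimal, nor that $A$ is biautomatic.
\end{rmk}

\subsection{Fix-sets and projections}

McCammond and Sulway embed $A$ in a group $G$ with a Garside structure, whose Garside element $\Delta$ lifts a Coxeter element. Garside's argument then shows that two conjugate elements are linked by a chain of conjugates which are all products of boundedly many simple elements and their inverses. In spherical type this confines the search to a finite set. In affine type it does not.

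\begin{example}\label{eg:A1}
In type $\tilde A_1$ the group $A=G$ is free of rank two. Its simple elements are $1$, $\Delta$, and elements $\tau_j$ for $j\in\Z$, with $\tau_j\tau_{j+1}=\Delta$. The products $\tau_0\tau_{2l}=\tau_0\Delta^{-l}\tau_0\Delta^l$, for $l\ge1$, have two simple factors each, but they are pairwise nonconjugate. The reflection of $\R$ corresponding to $\tau_j$ fixes the point $j$. Thus the parameter $l$, which is invisible to Garside length, is measured by the distance between the fix-sets of the two factors.
\end{example}

In higher rank, two such factors may be separated by a long word in a certain product $H$ of annular braid groups, and fix-sets drift along the axis of the Coxeter element as they are carried across this word. We prove in Theorem~\ref{thm:drift} that this drift is given, up to a uniformly bounded error, by a quasimorphism on $H$. This allows us to attach a pseudometric $d_Y$ on $G$ to each coset $Y$ of $H$. Our key result, Theorem~\ref{thm:proj}, says that a Garside normal path which avoids $Y$ has uniformly bounded $d_Y$-diameter. Word length is controlled by Garside length together with the $d_Y$, and we bound both along a suitable path from $1$ to $x$.

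\subsection{Discussion of related work}

Among affine Artin groups, those of type $\tilde A_n$ are biautomatic~\cite{CP}, and so have solvable conjugacy problem. Those of type $\tilde C_n$ have finite index in mapping class groups of punctured spheres~\cite{CC}, and can be treated by surface methods. Type $\tilde G_2$ is covered by the solution of Huang and Osajda for two-dimensional Artin groups~\cite{HO}. Types $\tilde B_n$ and $\tilde D_n$ have descriptions by orbifold braids~\cite{Allcock}, though we know of no treatment of conjugacy in these two families. To the best of our knowledge, the problem was open in types $\tilde E_6$, $\tilde E_7$, $\tilde E_8$, and $\tilde F_4$. Garside structures with infinitely many simple elements were found by Digne in types $\tilde A_n$ and $\tilde C_n$~\cite{DigneA,DigneC}. The general construction is in~\cite{McC,MS}, and Calvez~\cite{Calvez} used it to prove acylindrical hyperbolicity.

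Several of our ideas come from mapping class groups. The pseudometrics $d_Y$, the bounded image theorem, and the length estimates are modeled on the work of Masur and Minsky~\cite{MM}, which was applied to conjugacy there and by Tao~\cite{Tao}. Corollary~\ref{cor:Behrstock} is an analogue of Behrstock's inequality~\cite{Behrstock}, and the way we use it is in the spirit of Bestvina, Bromberg, and Fujiwara~\cite{BBF}. Our quasimorphism is built from the twist number of braids~\cite{Malyutin}. The new point is that such projections exist in all affine types, where no surface is available. The passage from Theorem~\ref{thm:main} to Corollary~\ref{cor:main} is the argument familiar from biautomatic groups~\cite{GS}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} sets up notation and states the results we need from~\cite{McC,MS}. In Section~\ref{sec:drift} we study fix-sets of simple elements and construct the quasimorphism, and in Section~\ref{sec:proj} we construct the projections. Section~\ref{sec:G} proves the analogue of Theorem~\ref{thm:main} for $G$. We deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:A}.

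\section{Preliminaries}\label{sec:prelim}

We discuss move-sets and fix-sets in Section~\ref{sec:movfix} and Coxeter elements in Section~\ref{sec:cox}. Section~\ref{sec:MS} describes the group $G$, and Section~\ref{sec:normal} its normal paths.

\subsection{Move-sets and fix-sets}\label{sec:movfix}

Let $W$ be the irreducible affine Coxeter group associated to $A$, with simple reflections $s_0,\dots,s_n$. It acts on a Euclidean space $E$ of dimension $n$, whose space of translations we denote by $V$. Until Section~\ref{sec:A} we assume $n\ge2$. All constants, including those implied by $O(\cdot)$, depend only on $W$ and on choices made once and for all.

The \emph{move-set} of an isometry $u$ is $\Mov(u)=\{uq-q\mid q\in E\}\subseteq V$, and its \emph{fix-set} is $\Fix(u)=\{q\in E\mid uq=q\}$. The fix-set of a reflection is its \emph{wall}. The move-set of a product of reflections lies in the span of their normal vectors. We call $u$ \emph{elliptic} if $\Fix(u)\ne\emptyset$. By~\cite{Carter}, applied to a point stabilizer, the reflection length of an elliptic $u\in W$ is the codimension of $\Fix(u)$. Hence for any shortest factorization $u=r_1\cdots r_l$ of an elliptic element into reflections,
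\begin{equation}\label{eq:fix}
\Fix(u)=\Fix(r_1)\cap\dots\cap\Fix(r_l).
\end{equation}

\subsection{Coxeter elements}\label{sec:cox}

Let $w=s_0s_1\cdots s_n$. This element has reflection length $n+1$ and no fixed point, and the fixed space of its linear part is a line $V_0$; see~\cite{McC}. So $w$ translates along a unique line, its \emph{axis}, which has direction $V_0$. Fix $N_0\ge1$ such that $w^{N_0}$ is a translation. Choose an affine \emph{height function} $\hgt\colon E\to\R$, constant in the directions orthogonal to $V_0$, with $\hgt(wq)=\hgt(q)+1$. The set $\Mov(w)$ is an affine hyperplane of $V$ which is orthogonal to $V_0$ and misses $0$, and $q\mapsto q-w^{-1}q$ induces an affine isomorphism $E/V_0\to\Mov(w)$.

As in~\cite{McC}, a reflection of $W$ is \emph{horizontal} if it preserves heights, that is, if its wall is parallel to the axis. Otherwise it is \emph{vertical}.

\begin{lemma}\label{lem:prism}
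The walls of the horizontal reflections cut out a closed chamber $\Pi$ with $w\Pi=\Pi$, such that for every vertical reflection $r$ the element $rw$ fixes a point of $\Pi$.
\end{lemma}

\begin{proof}
Read the indices of the $s_j$ modulo $n+1$, and define $g_j\in W$ for $j\in\Z$ by $g_0=1$ and $g_{j+1}=g_js_j$. If $\mathbf c$ is the fundamental alcove, then $(g_j\mathbf c)_{j\in\Z}$ is a $w$-invariant gallery, which crosses the walls of the reflections $r_j=g_js_jg_j^{-1}$. The element $r_jw=g_js_{j+1}\cdots s_{j+n}g_j^{-1}$ fixes a vertex $q$ of $g_j\mathbf c$. Then $r_jq=wq$ is higher than $q$, so $r_j$ is vertical. The gallery therefore stays in one chamber $\Pi$ for the horizontal reflections, and $w\Pi=\Pi$. It also follows the whole axis at bounded distance, so every vertical reflection is one of the $r_j$.
\end{proof}

The shape of $\Pi$ is determined in~\cite{McC} and~\cite[Sections 6 and 7]{MS}. There is an orthogonal decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_k$, with $1\le k\le3$, such that the horizontal reflections generate a product of affine Coxeter groups of types $\tilde A_{m_i-1}$, where $m_i=\dim V_i+1\ge2$. The element $w$ rotates each of these $k$ cyclic diagrams by one step. For example, $(m_1,m_2,m_3)=(2,3,5)$ in type $\tilde E_8$.

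Explicitly, $\Pi$ is the product of a line and $k$ simplices. It is defined by inequalities $\mu_{i,j}\ge0$, for $1\le i\le k$ and $j\in\Z/m_i\Z$, where the affine functions $\mu_{i,j}$ and their gradients $\alpha_{i,j}\in V_i$ satisfy
\begin{equation}\label{eq:mu}
\sum_j\mu_{i,j}=1,\qquad \mu_{i,j}\circ w=\mu_{i,j+1},\qquad
\langle\alpha_{i,j},\alpha_{i,l}\rangle=\kappa_i(2\delta_{j,l}-\delta_{j,l+1}-\delta_{j,l-1})
\end{equation}
for some $\kappa_i>0$. For integers $j<j'<j+m_i$, we write $(j,j')_i$ for the reflection with wall $\mu_{i,j+1}+\dots+\mu_{i,j'}=0$. We call these reflections \emph{bands}. They are exactly the horizontal reflections whose walls meet $\Pi$.

\subsection{Summary of previous results on Garside structures}\label{sec:MS}

The next theorem collects what we use from~\cite{MS}; see also the account in~\cite[Section 2]{PS}. An \emph{atom} of a monoid is a nontrivial element which is not a product of two nontrivial elements.

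\begin{thm}[McCammond and Sulway]\label{thm:MS}
There are a group $G$ acting on $E$ by isometries, a submonoid $G^+$, and an element $\Delta\in G^+$ acting as $w$, with the following properties.
\begin{enumerate}
\item\label{MS:lattice} The relation $u\le v\iff u^{-1}v\in G^+$ is a lattice order on $G$. The set $P=\{u\mid 1\le u\le\Delta\}$ of \emph{simple elements} generates the monoid $G^+$ and the group $G$. It is also the set of right divisors of $\Delta$ in $G^+$, and $\Delta^{-1}P\Delta=P$. Some homomorphism $G\to\Z$ is positive on $G^+\setminus\{1\}$. Distinct simple elements act as distinct isometries, and we identify them with these isometries.
\item\label{MS:rows} We have $P=P_0\sqcup P_1$. The set $P_0$ is finite and contains $1$, $\Delta$, and all bands, and its elements commute with the translations in $V_0$. Each $b\in P_1$ is an elliptic element of $W$. Its factorizations into atoms are its shortest factorizations into reflections of $W$, and each of them involves a vertical reflection. The reflection lengths of $b$ and $b^{-1}w$ add up to $n+1$.
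\item\label{MS:H} The subgroup $H=\langle P_0\rangle$ is a direct product $H_1\times\dots\times H_k$, and $\Delta=\Delta_1\cdots\Delta_k$ with $\Delta_i\in H_i$. The group $H_i$ is the semidirect product of the Artin group of type $\tilde A_{m_i-1}$ on the generators $\sigma_{i,j}=(j-1,j)_i$ with $\langle\Delta_i\rangle\cong\Z$, where $\Delta_i\sigma_{i,j}\Delta_i^{-1}=\sigma_{i,j-1}$. For $j<j'<j''<j+m_i$ we have
\begin{equation}\label{eq:band}
(j',j'')_i\,(j,j')_i=(j,j')_i\,(j,j'')_i .
\end{equation}
\item\label{MS:amalgam} Let $\omega_i\colon H\to\Z$ be the exponent sum of $\Delta_i$, and let $D\le H$ be the subgroup on which $\omega_1=\dots=\omega_k$. Then $G=A*_DH$, and $P_1\subseteq A$.
\item\label{MS:word} The word problem in $A$ is solvable.
\end{enumerate}
\end{thm}

In the notation of~\cite{MS,PS}, we have $G=C_w$, $H=F_w$, $D=D_w$, $A\cong W_w$, $P=[1,w]^C$, and $P_0=[1,w]^F$, while $P_1$ is the middle row of $[1,w]^W$. Parts~\eqref{MS:lattice}, \eqref{MS:amalgam}, and~\eqref{MS:word} come from Theorems A--D and Section~9 of~\cite{MS}. Part~\eqref{MS:rows} comes from Sections~5 and~7 there, where it is shown in particular that a minimal factorization of $w$ never contains both a vertical reflection and a factored translation. For part~\eqref{MS:H}, it is shown in~\cite[Section 7]{MS} that $P_0$ is a product of noncrossing partition lattices of types $B_{m_i}$, and that $H$ is the product of the corresponding annular braid groups. We have written these using the presentation of~\cite{KP}. If $\Delta_i$ is viewed as the permutation $l\mapsto l+1$ of $\Z$ and bands as periodic transpositions, composed from left to right, then both sides of~\eqref{eq:band} are the simple element $j\mapsto j'\mapsto j''\mapsto j$. When $k=1$ we have $G=A$.

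Left multiplication by any element and right multiplication by $\Delta$ are automorphisms of the lattice $G$. Any factor in $G^+$ of a simple element is simple. For $b\in P_1$ we put
\[
Q(b)=\Fix(b)\cap\Pi .
\]

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item\label{b:H} We have $H\cap P=P_0$. Every left coset of $H$ is closed under $\wedge$, $\vee$, and right multiplication by $\Delta^{\pm1}$.
\item\label{b:Q} If $b\in P_1$, then $Q(b)$ is nonempty, and every factor of $b$ in $G^+$ fixes $\Fix(b)$ pointwise.
\item\label{b:bands} If $a\in P_0$ and $a\le b\in P_1$, then $a$ is a product of bands, and no $c\in P_1$ satisfies $c\le a$.
\item\label{b:finite} Conjugation by $\Delta$ has finitely many orbits on $P_1$. The sets $Q(b)$ are compact and have diameter $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H'$ be the centralizer of $\Delta^{N_0}$ in $G$. It is the fixed set of a lattice automorphism, so it is closed under $\wedge$ and $\vee$. It contains $P_0$. It contains no $b\in P_1$, since by~\eqref{eq:fix} the set $\Fix(b)$ lies in the wall of a vertical reflection, and so is not invariant under $w^{N_0}$. For $u\in H'$, the elements $\Delta^t\wedge u$ of $H'$ lead from a power of $\Delta$ to $u$ by simple steps (see Section~\ref{sec:normal}). These steps lie in $H'\cap P=P_0$. Thus $H'=H$, which proves~\eqref{b:H}.

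The second claim in~\eqref{b:Q} follows from~\eqref{eq:fix} and Theorem~\ref{thm:MS}\eqref{MS:rows}. For the first, note that $\Delta b^{-1}\in P_1$. A shortest reflection factorization of this element involves a vertical reflection $r$, which we may move to the front by conjugating the earlier factors. So $b$ is a factor of $r^{-1}\Delta\in P_1$. The latter acts as $rw$, and so fixes a point of $\Pi$ by Lemma~\ref{lem:prism}.

In~\eqref{b:bands}, any factorization of $a$ into atoms extends to one of $b$. It is therefore a shortest reflection factorization of an elliptic element, and all of its walls contain $Q(b)$. They also contain $\Fix(a)$, which is invariant under $V_0$. So all of these atoms are bands. An element $c\in P_1$ with $c\le a$ would contribute a vertical reflection to some such factorization.

For~\eqref{b:finite}, we have $Q(\Delta b\Delta^{-1})=wQ(b)$. So every orbit contains an element which fixes a point of the compact set $\Pi\cap\hgt^{-1}[0,1]$, and $W$ has only finitely many such elements. Each $Q(b)$ is compact because it lies in the wall of a vertical reflection.
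\end{proof}

For $b\in P_1$, let $h(b)$ be the minimal height of a point of $Q(b)$. Then $h(\Delta^{-1}b\Delta)=h(b)-1$. We fix a finite set $\Sigma\subseteq P$ which contains $P_0$ and meets every orbit in Lemma~\ref{lem:basic}\eqref{b:finite}. It generates $G$, and we write $|\cdot|$ for the corresponding word length.

\subsection{Normal paths}\label{sec:normal}

If $g$ is a product of $N$ elements of $P^{\pm1}$, then $\Delta^{-N}\le g\le\Delta^N$, by induction on $N$. The \emph{normal path} from $u$ to $v$ is the sequence $\gamma(u,v)=(\gamma_t)_{t\in\Z}$ given by
\[
\gamma_t=u\Delta^t\wedge v .
\]
It satisfies $\gamma_t\le\gamma_{t+1}\le\gamma_t\Delta$ and $\gamma(gu,gv)=g\gamma(u,v)$. If $\Delta^{-N}\le u^{-1}v\le\Delta^N$, then $\gamma_t=u\Delta^t$ for $t\le-N$ and $\gamma_t=v$ for $t\ge N$. For $t_0\le t\le t_1$, expanding the right-hand side gives
\begin{equation}\label{eq:normal}
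\gamma_t=\gamma_{t_0}\Delta^{t-t_0}\wedge\gamma_{t_1}.
\end{equation}

From now on, \emph{coset} means left coset of $H$ in $G$. By~\eqref{eq:normal} and Lemma~\ref{lem:basic}\eqref{b:H}, the times $t$ at which $\gamma_t$ lies in a given coset form an interval. The cosets met by $\gamma(u,v)$ are thus linearly ordered, and with $N$ as above there are at most $2N+1$ of them.

\section{Fix-sets and a quasimorphism}\label{sec:drift}

For $b,b'\in P_1$ and $a\in P_0$, we write $b\xrightarrow{a}b'$ if there is a $c\in P_1$ such that
\[
c\le b',\qquad ac\in P_1,\qquad b\le ac .
\]
This section is devoted to the following result. Its force lies in the fact that the error term does not depend on the length of the sequence.

\begin{thm}[Drift of fix-sets]\label{thm:drift}
There is a function $\rho\colon H\to\R$ such that:
\begin{enumerate}
\item $\rho(yy')=\rho(y)+\rho(y')+O(1)$ and $\rho(y\Delta)=\rho(y)+1$ for all $y,y'\in H$; and
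\item whenever $b_0\xrightarrow{a_1}b_1\xrightarrow{a_2}\cdots\xrightarrow{a_N}b_N$, we have
\[
h(b_0)=\rho(a_1\cdots a_N)+h(b_N)+O(1).
\]
\end{enumerate}
\end{thm}

We introduce coordinates on $\Pi$ in Section~\ref{sec:coords}, show in Section~\ref{sec:collapse} that fix-sets are carried to fix-sets by monotone maps, and complete the proof in Section~\ref{sec:rho}.

\subsection{Coordinates}\label{sec:coords}

\begin{lemma}\label{lem:e}
There are vectors $e_{i,j}$, for $1\le i\le k$ and $j\in\Z/m_i\Z$, which span $V$ and have the following properties.
\begin{enumerate}
\item\label{e:mu} Translation by $e_{i,j}$ adds $1$ to $\mu_{i,j}$, subtracts $1$ from $\mu_{i,j+1}$, and preserves the other functions $\mu_{i',l}$. It changes heights by a number $\eta_i$ which does not depend on $j$.
\item\label{e:pos} Every vertical reflection has a normal vector $\alpha$ with $\langle\alpha,e_{i,j}\rangle\ge0$ for all $i,j$.
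\item\label{e:perp} If $r=(j,j')_i$ and $rw$ is written as a product of $n$ reflections, then the normal vectors of these reflections are orthogonal to $e_{i,j+1}+\dots+e_{i,j'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An affine function on $\Mov(w)$ extends uniquely to a linear function on $V$. So there are unique vectors $\epsilon_{i,j}$ with
\begin{equation}\label{eq:eps}
\langle\epsilon_{i,j},\,q-w^{-1}q\rangle=\mu_{i,j}(q)\qquad\text{for all }q\in E .
\end{equation}
Put $e_{i,j}=\epsilon_{i,j}/\kappa_i$, and let $\bar w$ be the linear part of $w$. Taking linear parts in~\eqref{eq:eps} gives $(1-\bar w)\epsilon_{i,j}=\alpha_{i,j}$, and replacing $q$ by $w^{-1}q$ gives $\bar w\epsilon_{i,j}=\epsilon_{i,j-1}$. Hence $\epsilon_{i,j}-\epsilon_{i,j-1}=\alpha_{i,j}$. The vector $\sum_j\epsilon_{i,j}$ pairs to $1$ with all of $\Mov(w)$, so it is a nonzero vector in $V_0$. It follows that the $e_{i,j}$ span $V$, and that their components in $V_0$ do not depend on $j$. Moreover, the function $j\mapsto\langle\alpha_{i',l},\epsilon_{i,j}\rangle$ has sum zero, and its successive differences are $\langle\alpha_{i',l},\alpha_{i,j}\rangle$. By~\eqref{eq:mu}, it vanishes if $i'\ne i$, and equals $\kappa_i(\delta_{j,l}-\delta_{j+1,l})$ if $i'=i$. This proves~\eqref{e:mu}.

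If $r$ is vertical, then by Lemma~\ref{lem:prism} there is a $q\in\Pi$ with $w^{-1}q=rq$. The vector $\alpha=q-w^{-1}q$ is nonzero and normal to the wall of $r$, so~\eqref{e:pos} follows from~\eqref{eq:eps}.

In~\eqref{e:perp}, let $U$ be the span of the $n$ normal vectors, and put $e=e_{i,j+1}+\dots+e_{i,j'}$. If $U=V$, then the $n$ walls have a common point. This is impossible since $rw$ increases heights. On the other hand $U$ contains $\Mov(rw)$, and so contains $q-w^{-1}q$ for every $q\in\Fix(r)$. By~\eqref{eq:eps} these vectors form the set $\Mov(w)\cap e^\perp$. This is an affine hyperplane of $e^\perp$ which misses $0$, so it spans $e^\perp$. Therefore $U=e^\perp$.
\end{proof}

Let $\cF$ be the set of tuples $F=(F_1,\dots,F_k)$ of nondecreasing functions $F_i\colon\Z\to\R$ with $F_i(j+m_i)=F_i(j)+1$. Fix a point $o$ of the axis, so that $\mu_{i,j}(o)=1/m_i$, and define
\begin{equation}\label{eq:Theta}
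\Theta(F)=o+\sum_{i=1}^k\sum_{j=1}^{m_i}\Big(F_i(j)-\frac j{m_i}\Big)e_{i,j}.
\end{equation}
By Lemma~\ref{lem:e} we have $\mu_{i,j}(\Theta(F))=F_i(j)-F_i(j-1)$ and $\Theta(\cF)=\Pi$. In particular, the band $(j,j')_i$ fixes $\Theta(F)$ if and only if $F_i(j)=F_i(j')$.

\subsection{Collapsing maps}\label{sec:collapse}

For a band $r=(j,j')_i$, let $\varphi_r\colon\Z\to\Z$ be the map which sends each interval $[j,j']+lm_i$ to its left endpoint and fixes all other integers. It is nondecreasing and commutes with translation by $m_i$. For $F\in\cF$, let $F^r\in\cF$ be obtained by replacing $F_i$ with $F_i\circ\varphi_r$.

\begin{example}
Let $m_i=3$, and drop $i$ from the notation. Applying the maps $\varphi_r$ for the letters of $(\sigma_0\sigma_{-1}\sigma_{-2})^N$ from left to right takes $0$ to $-3N$. For the word $(\sigma_0\sigma_{-1})^N$, the integer $0$ is taken to $-2$ for all $N\ge1$. Since the $\sigma_j$ are all conjugate, no homomorphism on $H_i$ records this displacement up to bounded error. This is why Theorem~\ref{thm:drift} involves a quasimorphism.
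\end{example}

\begin{lemma}\label{lem:collapse}
Let $r$ be a band, and suppose that $c$ and $rc$ both lie in $P_1$. If $F\in\cF$ and $\Theta(F)\in Q(c)$, then $\Theta(F^r)\in Q(rc)$.
\end{lemma}

\begin{proof}
Write $r=(j,j')_i$, $m=m_i$, and $I=\{j+1,\dots,j'\}+m\Z$. The point $\Theta(F^r)$ lies in $\Pi$ and is fixed by $r$. So it suffices to show that it is fixed by each reflection $r'$ in a shortest factorization of $c$. By~\eqref{eq:fix}, such an $r'$ fixes $\Theta(F)$. By Theorem~\ref{thm:MS}\eqref{MS:rows}, applied to $rc$, it occurs in a factorization of $rw$ into $n$ reflections. Its normal vector $\alpha$ is therefore orthogonal to $e_{i,j+1}+\dots+e_{i,j'}$.

If $r'$ is vertical, then Lemma~\ref{lem:e}\eqref{e:pos} forces $\alpha$ to be orthogonal to each $e_{i,l}$ with $l\in I$. Since $\Theta(F^r)-\Theta(F)$ is a linear combination of these vectors, $r'$ fixes $\Theta(F^r)$.

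If $r'$ is horizontal, then it is a band $(l,l')_{i'}$, and there is nothing to prove unless $i'=i$. In that case, orthogonality says that $l\in I$ if and only if $l'\in I$. If neither lies in $I$, then $\varphi_r$ fixes $l$ and $l'$, and we are done. If both lie in the same translate of $\{j+1,\dots,j'\}$, then $\varphi_r(l)=\varphi_r(l')$, and we are again done. Otherwise we may assume $j<l\le j'$ and $l'>j+m$. Take $F'\in\cF$ with $\Theta(F')\in Q(rc)$, using Lemma~\ref{lem:basic}\eqref{b:Q}. This point is fixed by $r$ and by $r'$, so $F'_i$ is constant on $[j,j']\cup[l,l']\supseteq[j,j+m]$. This contradicts $F_i'(j+m)=F_i'(j)+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:drift}}\label{sec:rho}

The maps $\varphi_r$ are not invertible, but they are shadowed by a group action. For $l\in\Z$, let $U_l=[l-\frac12,l]\subseteq\R$.

\begin{lemma}\label{lem:line}
The group $H_i$ has a right action on $\R$ by increasing homeomorphisms commuting with translation by $m_i$, such that $\xi\cdot\Delta_i=\xi+1$ for all $\xi$, and $U_l\cdot r\subseteq U_{\varphi_r(l)}$ for all $l\in\Z$ and all bands $r=(j,j')_i$.
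\end{lemma}

\begin{proof}
We drop $i$ from the notation, and use the Nielsen--Thurston action of a braid group on the line (see~\cite{SW}). Give $\mathbb C\setminus\Z$ its complete hyperbolic metric. Its quotient by $m\Z$ is a sphere with $m+2$ cusps. Identify the universal cover with the upper half-plane, in such a way that the region $\operatorname{Im}z>0$ of $\mathbb C\setminus\Z$ lifts to the ideal polygon with vertices $\Z\cup\{\infty\}$, with the puncture $l$ corresponding to the vertex $l$. By symmetry, the ray $\operatorname{Re}z=l$, $\operatorname{Im}z>0$ lifts to the geodesic from $\infty$ to $l$, and the line $\operatorname{Re}z=l-\frac12$ lifts to the geodesic from $\infty$ to $l-\frac12$.

Consider an $m$-periodic homeomorphism of $\mathbb C\setminus\Z$ supported within bounded distance of the real line. It has a unique lift which is the identity on a horoball at $\infty$. This lift extends to an increasing homeomorphism of $\R$, which commutes with translation by $m$ and depends only on the isotopy class of the original homeomorphism. Let $\sigma_j$ act in this way through the periodic half-twist about $[j-1,j]+m\Z$ in which $j$ passes above $j-1$, and let $\Delta$ act by $\xi\mapsto\xi+1$. The half-twists satisfy the braid relations, and these relations are unchanged by reversing words. Also $\xi\cdot\Delta\sigma_j\Delta^{-1}=\xi\cdot\sigma_{j-1}$. So we obtain a right action, by Theorem~\ref{thm:MS}\eqref{MS:H}.

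We claim that the band $(j,j')$ sends $j'$ to $j$, fixes $l-\frac12$ for all integers $l\notin(j,j']+m\Z$, and fixes all integers $l\notin[j,j']+m\Z$. For $j'=j+1$, this is read off from the effect of the half-twist on the rays and lines above. The general case follows by induction on $j'-j$, since $(j,j'+1)=(j,j')^{-1}\sigma_{j'+1}(j,j')$ by~\eqref{eq:band}. Thus $(j,j')$ maps $[j-\frac12,j']$ onto $U_j$, and preserves $U_l$ for $l\notin[j,j']+m\Z$.
\end{proof}

We can now prove Theorem~\ref{thm:drift}. For $y=(y_1,\dots,y_k)\in H$, define
\[
\rho(y)=\sum_{i=1}^k\eta_i\,(0\cdot y_i)+\Big(1-\sum_{i=1}^k\eta_i\Big)\omega_1(y).
\]
Any nondecreasing map $\Phi$ of $\R$ or $\Z$ which commutes with translation by $m$ satisfies
\begin{equation}\label{eq:circle}
|\Phi(\xi)-\xi-\Phi(0)|\le m\qquad\text{for all }\xi .
\end{equation}
Part (1) follows from this and Lemma~\ref{lem:line}.

For part (2), first consider a single step $b\xrightarrow{a}b'$, with $c$ as in the definition. By Lemma~\ref{lem:basic}, the element $a$ is a product of bands, $Q(b')\subseteq Q(c)$, and $Q(ac)\subseteq Q(b)$. Multiplying $c$ on the left by these bands one at a time produces simple elements outside $H$, that is, elements of $P_1$. So Lemma~\ref{lem:collapse} carries points of $Q(b')$ to points of $Q(b)$.

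Concatenating the factorizations of the $a_t$, write $y=a_1\cdots a_N=r_1\cdots r_l$ as a product of bands. Let $\Phi_i$ be the composite of the maps $\varphi_{r_t}$ with $r_t\in H_i$, applied in order of increasing $t$. Choose $F\in\cF$ with $\Theta(F)\in Q(b_N)$, and put $F'=(F_i\circ\Phi_i)_i$. By the previous paragraph, $\Theta(F')\in Q(b_0)$. Now $|F_i(j)-F_i(j')-(j-j')/m_i|\le1$ for all $j,j'$. So by~\eqref{eq:Theta} and~\eqref{eq:circle},
\[
\hgt\Theta(F')-\hgt\Theta(F)=\sum_i\eta_i\sum_{j=1}^{m_i}\big(F_i(\Phi_i(j))-F_i(j)\big)=\sum_i\eta_i\Phi_i(0)+O(1).
\]
The left-hand side is $h(b_0)-h(b_N)+O(1)$, by Lemma~\ref{lem:basic}\eqref{b:finite}. The right-hand side is $\rho(y)+O(1)$, since $0\cdot y_i\in U_{\Phi_i(0)}$ and $\omega_1(y)=0$. \qed

\section{Projections to cosets}\label{sec:proj}

In this section we prove the following theorem. We define the projections in Section~\ref{sec:pi}, give the proof in Section~\ref{sec:BGI}, and record consequences in Section~\ref{sec:cons}.

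\begin{thm}[Projections]\label{thm:proj}
There are a constant $K\ge1$ and pseudometrics $d_Y$ on $G$, one for each coset $Y$, such that $d_{gY}(gu,gv)=d_Y(u,v)$ and the following hold for all $g,u,v\in G$.
\begin{enumerate}
\item\label{p:lip} We have $d_Y(u,v)\le K|u^{-1}v|$.
\item\label{p:Delta} If $v\notin Y$, then $d_Y(v,v\Delta^j)=0$. If $v\in Y$, then $d_Y(v,v\Delta^j)=|j|$, and the function $j\mapsto d_Y(u,v\Delta^j)$ on $\Z$ is convex, with minimum at most $K$.
\item\label{p:stab} If $gY=Y$, then $|d_Y(u,gu)-d_Y(v,gv)|\le K$.
\item\label{p:BGI} If consecutive terms $\gamma_{t_0},\gamma_{t_0+1},\dots,\gamma_{t_1}$ of a normal path all lie outside $Y$, then $d_Y(\gamma_{t_0},\gamma_{t_1})\le K$.
\end{enumerate}
\end{thm}

We refer to part~\eqref{p:BGI} as \emph{bounded image}. In view of part~\eqref{p:Delta}, it also shows that $d_Y(u,\gamma_t)\le K$ if $\gamma(u,v)$ avoids $Y$ at all times up to and including $t$.

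\subsection{The projection to $H$}\label{sec:pi}

Let $u\in G$. The set $\{y\in H\mid y\le u\}$ contains a power of $\Delta$ and is closed under joins. The homomorphism in Theorem~\ref{thm:MS}\eqref{MS:lattice} is strictly increasing and bounded above on this set, so the set has a greatest element $u^-$. Put
\[
u^*=u\wedge u^-\Delta\qquad\text{and}\qquad b(u)=(u^-)^{-1}u^*\in P .
\]
The maps $u\mapsto u^-$ and $u\mapsto u^*$ preserve the order, and commute with left multiplication by $H$ and with right multiplication by $\Delta$. If $u\notin H$, then $b(u)\ne1$, and so $b(u)\in P_1$ by the maximality of $u^-$. Define
\[
\pi(u)=\begin{cases}\rho(u)&\text{if }u\in H,\\ \rho(u^-)+h(b(u))&\text{if }u\notin H.\end{cases}
\]
By Theorem~\ref{thm:drift}(1), for $y\in H$ and $u\in G$ we have
\begin{equation}\label{eq:pi}
\pi(yu)=\rho(y)+\pi(u)+O(1),\qquad
\pi(u\Delta)=\begin{cases}\pi(u)+1&\text{if }u\in H,\\ \pi(u)&\text{if }u\notin H.\end{cases}
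\end{equation}

For $u,v\notin H$, we write $u\prec v$ if $u\le v\le u\Delta$ and $u^*\not\le v^-$. This relation is preserved by right multiplication by $\Delta$.

\begin{lemma}\label{lem:chain}
If $u_0\prec u_1\prec\dots\prec u_N$, then $\pi(u_N)=\pi(u_0)+O(1)$.
\end{lemma}

\begin{proof}
Suppose $u\prec v$. Then $u^-\le v^-\le u^-\Delta$, so $a=(u^-)^{-1}v^-\in P_0$. Write the simple element $a\vee b(u)$ as $ac$ with $c\in P$. Then $v^-c=v^-\vee u^*\le v$, so $c\le b(v)$. Since $u^*\not\le v^-$ we have $c\ne1$, and so $c\notin H$ by the maximality of $v^-$. Thus $c$ and $ac$ lie in $P_1$, and $b(u)\xrightarrow{a}b(v)$.

Applying this to each step, we obtain from Theorem~\ref{thm:drift} that
\[
h(b(u_0))-h(b(u_N))=\rho\big((u_0^-)^{-1}u_N^-\big)+O(1)=\rho(u_N^-)-\rho(u_0^-)+O(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dichotomy}
If $u,v\notin H$ and $u\le v\le u\Delta$, then $u\prec v$ or $v\prec u\Delta$.
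\end{lemma}

\begin{proof}
Otherwise $u^*\le v^-\le v^*\le u^-\Delta$. With $a=(u^-)^{-1}v^-\in P_0$, this says that $b(u)\le a\le a\,b(v)\le\Delta$. Both $b(u)$ and $a\,b(v)$ lie in $P_1$, which contradicts Lemma~\ref{lem:basic}\eqref{b:bands}.
\end{proof}

\begin{lemma}\label{lem:persist}
Let $\gamma_t,\gamma_{t+1},\gamma_{t+2}$ be consecutive terms of a normal path, all outside $H$. If $\gamma_t\prec\gamma_{t+1}$, then $\gamma_{t+1}\prec\gamma_{t+2}$.
\end{lemma}

\begin{proof}
Suppose $\gamma_{t+1}^*\le\gamma_{t+2}^-$. Since $\gamma_t^*\le\gamma_{t+1}^*$, we obtain using~\eqref{eq:normal} that
\[
\gamma_t^*\le\gamma_t^-\Delta\wedge\gamma_{t+2}^-\le\gamma_t\Delta\wedge\gamma_{t+2}=\gamma_{t+1}.
\]
The second term lies in $H$, so it is at most $\gamma_{t+1}^-$. This contradicts $\gamma_t\prec\gamma_{t+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:proj}}\label{sec:BGI}

Define
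\[
d_Y(u,v)=\sup_{y\in Y}|\pi(y^{-1}u)-\pi(y^{-1}v)| .
\]
By~\eqref{eq:pi}, the difference inside the absolute value changes by $O(1)$ as $y$ varies in $Y$. So the $d_Y$ are finite pseudometrics, and they are equivariant by construction. Part~\eqref{p:Delta} follows from~\eqref{eq:pi}, since a supremum of convex functions is convex. For part~\eqref{p:stab}, note that if $gY=Y$ and $y\in Y$, then $\pi(y^{-1}gu)-\pi(y^{-1}u)=\rho(y^{-1}gy)+O(1)$ for all $u$.

For the remaining parts, left translation allows us to assume that $Y=H$, and to bound differences of values of $\pi$. In~\eqref{p:lip} we may also assume $v=us$ with $s\in\Sigma$. If $u$ or $v$ lies in $H$, then the bound follows from~\eqref{eq:pi}, as $\Sigma$ is finite. If not, it follows from Lemmas~\ref{lem:chain} and~\ref{lem:dichotomy}, as $\pi(u\Delta)=\pi(u)$.

In~\eqref{p:BGI}, Lemmas~\ref{lem:dichotomy} and~\ref{lem:persist} give a time $\tau\in[t_0,t_1]$ such that $\gamma_t\prec\gamma_{t+1}$ for $\tau\le t<t_1$, and $\gamma_{t+1}\prec\gamma_t\Delta$ for $t_0\le t<\tau$. We thus have two chains
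\[
\gamma_\tau\prec\gamma_{\tau+1}\prec\dots\prec\gamma_{t_1}\qquad\text{and}\qquad
\gamma_\tau\prec\gamma_{\tau-1}\Delta\prec\dots\prec\gamma_{t_0}\Delta^{\tau-t_0}.
\]
By Lemma~\ref{lem:chain} and~\eqref{eq:pi}, both $\pi(\gamma_{t_0})$ and $\pi(\gamma_{t_1})$ equal $\pi(\gamma_\tau)+O(1)$. \qed

\subsection{Consequences of bounded image}\label{sec:cons}

When an argument of $d_Y$ is a set, we mean the infimum over that set.

\begin{corollary}\label{cor:Behrstock}
Let $Y\ne Z$ be cosets, and let $u,v\in G$.
\begin{enumerate}
\item\label{c:diam} The $d_Y$-diameter of $Z$ is at most $K$.
\item\label{c:order} If $d_Y(u,v)>K$, then $\gamma(u,v)$ meets $Y$. If $\gamma(u,v)$ meets first $Y$ and later $Z$, then $d_Z(u,Y)\le K$ and $d_Y(v,Z)\le K$.
\item\label{c:ineq} At least one of $d_Y(u,Z)$ and $d_Z(u,Y)$ is at most $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
A normal path between points of $Z$ stays in $Z$, which gives~\eqref{c:diam}. Part~\eqref{c:order} follows from bounded image, since a normal path meets each coset in an interval. For~\eqref{c:ineq}, take a normal path from $u$ to a point of $Y$. Either it reaches $Y$ without having met $Z$, or it reaches $Z$ without having met $Y$. Now apply bounded image.
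\end{proof}

\begin{lemma}\label{lem:sum}
For any finite set $\cY$ of cosets and any $u,v\in G$,
\[
\sum_{Y\in\cY}d_Y(u,v)\le K|u^{-1}v|+7K\,\#\cY .
\]
\end{lemma}

\begin{proof}
We may assume that $d_Y(u,v)>7K$ for all $Y\in\cY$, so that $\gamma(u,v)$ meets all of these cosets. Fix a geodesic from $u$ to $v$ in the Cayley graph of $(G,\Sigma)$. Call one of its vertices $q$ \emph{active for $Y$} if $d_Y(u,q)>3K$ and $d_Y(v,q)>3K$. Along the geodesic, $d_Y(u,\cdot)$ changes in steps of size at most $K$. So if $\nu_Y$ vertices are active for $Y$, then $d_Y(u,v)-6K\le(\nu_Y+1)K$.

It now suffices to show that no vertex $q$ is active for two cosets $Y,Z\in\cY$. Say $\gamma(u,v)$ meets $Y$ before $Z$. By Corollary~\ref{cor:Behrstock}, either $d_Y(q,Z)\le K$, and then $d_Y(q,v)\le3K$, or $d_Z(q,Y)\le K$, and then $d_Z(q,u)\le3K$.
\end{proof}

For $g\in G$ and a coset $Y$ with $gY\ne Y$, put $\delta_g(Y)=d_Y(g^{-1}Y,gY)$. This is constant on the $\langle g\rangle$-orbit of $Y$. The next lemma says that when $\delta_g(Y)$ is large, this orbit behaves like an orbit of vertices on the axis of a tree automorphism.

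\begin{lemma}\label{lem:axis}
Suppose $gY\ne Y$ and $\delta_g(Y)>3K$, and let $u\in G$. Then the $\langle g\rangle$-orbit of $Y$ contains:
\begin{enumerate}
\item\label{a:one} at most one coset $Z$ with $d_Z(u,g^{-1}Z)\le K$ and $d_Z(gu,gZ)\le K$; and
\item\label{a:big} at least one coset $Z$ with $\delta_g(Y)\le2d_Z(u,gu)+2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $q\in G$ \emph{early} if $d_Y(q,g^{-1}Y)\le K$, and \emph{late} if $d_Y(q,gY)\le K$. No element is both. By Corollary~\ref{cor:Behrstock}\eqref{c:ineq} for the cosets $Y$ and $g^{-1}Y$, if $q$ is not early then $gq$ is late, and hence $g^jq$ is late for all $j\ge1$. For $Z=g^{-j}Y$, the condition in~\eqref{a:one} says that $g^ju$ is early and $g^{j+1}u$ is late. This holds for at most one $j$.

For~\eqref{a:big}, choose $y\in Y$. Then $g^{-1}y$ is early and $gy$ is late. So $g^jy$ is early for all $j\le-1$ and late for all $j\ge1$. In particular $g^jy\notin g^{-1}Y$ for $j\ge1$, so the cosets $g^jY$ are pairwise distinct. The path $\gamma(u,y)$ meets only finitely many of them, and therefore $d_Y(g^ju,g^jy)\le K$ when $|j|$ is large. As $\delta_g(Y)>3K$, it follows that $g^ju$ is not early for $j\gg0$. Likewise $g^ju$ is not late for $j\ll0$, and then $g^{j-1}u$ is early. So there is a largest $j$ such that $g^ju$ is early. Then $g^{j+2}u$ is late, and
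\[
\delta_g(Y)\le d_Y(g^ju,g^{j+1}u)+d_Y(g^{j+1}u,g^{j+2}u)+2K .
\]
Thus one of $Z=g^{-j}Y$ and $Z=g^{-j-1}Y$ is as required.
\end{proof}

\section{Conjugation in the Garside group}\label{sec:G}

In Section~\ref{sec:lift} we convert normal paths into paths in the locally finite Cayley graph of $(G,\Sigma)$. We then bound conjugates along these paths in Section~\ref{sec:conjG}.

\subsection{Lifting normal paths}\label{sec:lift}

\begin{lemma}\label{lem:lift}
Let $u,v\in G$ with $\Delta^{-N}\le u^{-1}v\le\Delta^N$, and let $\cY$ be the set of cosets met by $\gamma(u,v)=(\gamma_t)$. There is a path from $u$ to $v$ in the Cayley graph of $(G,\Sigma)$ such that:
\begin{enumerate}
\item\label{l:on} each of its vertices lies in some $\gamma_t\langle\Delta\rangle$, and it meets each coset in a subpath or not at all;
\item\label{l:between} $d_Y(u,p)\le d_Y(u,v)+2K$ for each of its vertices $p$ and each coset $Y$; and
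\item\label{l:length} its length is at most $(2N+1)(4K+1)+\sum_{Y\in\cY}d_Y(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $-N\le t<N$ we choose an integer $j_t$, and put $p_t=\gamma_t\Delta^{j_t}$ and $q_{t+1}=\gamma_{t+1}\Delta^{j_t}$. If $\gamma_t^{-1}\gamma_{t+1}\in P_1$, choose $j_t$ so that $p_t^{-1}q_{t+1}\in\Sigma$. If $\gamma_t^{-1}\gamma_{t+1}\in P_0$, then $p_t^{-1}q_{t+1}\in\Sigma$ for any choice, and we use Theorem~\ref{thm:proj}\eqref{p:Delta} to arrange that $d_{\gamma_tH}(u,p_t)\le K$. Put $q_{-N}=u$ and $p_N=v$. Our path goes from each $q_t$ to $p_t$ along a power of $\Delta$, and from $p_t$ to $q_{t+1}$ in one step. Part~\eqref{l:on} follows from Section~\ref{sec:normal}.

If $\gamma_t\notin Y$, then the normal path avoids $Y$ either up to time $t$ or from time $t$ on. So every point of $\gamma_t\langle\Delta\rangle$ is within $d_Y$-distance $K$ of $u$ or of $v$, which gives~\eqref{l:between} for these vertices.

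Now let $Y\in\cY$, and let $[t_0,t_1]$ be the set of $t\in[-N,N]$ with $\gamma_t\in Y$. By construction, $d_Y(u,p_t)\le K$ for $t_0\le t<t_1$. By the previous paragraph and Theorem~\ref{thm:proj}\eqref{p:lip}, we then have $d_Y(u,q_t)\le2K$ for $t_0\le t\le t_1$, and $d_Y(p_{t_1},v)\le2K$. The convexity in Theorem~\ref{thm:proj}\eqref{p:Delta} gives~\eqref{l:between} for all vertices in $Y$. Finally, the subpath from $q_t$ to $p_t$ has length $d_Y(q_t,p_t)$. This is at most $3K$ for $t_0\le t<t_1$, and at most $d_Y(u,v)+4K$ for $t=t_1$. Summing proves~\eqref{l:length}.
\end{proof}

\begin{rmk}
Let $N(g)$ be the least $N\ge0$ with $\Delta^{-N}\le g\le\Delta^N$. Lemmas~\ref{lem:sum} and~\ref{lem:lift} show that, up to multiplicative constants, $|g|$ equals $N(g)$ plus the sum of those $d_Y(1,g)$ which exceed $K$. This is an analogue of the distance formula of~\cite{MM}.
\end{rmk}

\subsection{Conjugates along lifted paths}\label{sec:conjG}

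For $x\in G$, we call a path from $1$ to $x$ given by Lemma~\ref{lem:lift}, with $N=|x|$, a \emph{lifted path} for $x$.

\begin{thm}\label{thm:G}
A lifted path for $x\in G$ has length $O(|x|)$. For each of its vertices $p$ and each $g\in G$, we have $|p^{-1}gp|=O(L)$, where $L=\max\{|g|,|x^{-1}gx|\}$.
\end{thm}

\begin{proof}
We may assume that $x\neq 1$ and $L\ge1$. The first claim follows from Lemmas~\ref{lem:sum} and~\ref{lem:lift}\eqref{l:length}. Write $\gamma=\gamma(1,x)$, and choose $t$ with $p\in\gamma_t\langle\Delta\rangle$. For every coset $Y$,
\begin{equation}\label{eq:KL}
d_Y(1,g)\le KL\qquad\text{and}\qquad d_Y(x,gx)\le KL .
\end{equation}

\smallskip\noindent\emph{Step 1: Garside length.} Since $g\le\Delta^L$ and $gx\le x\Delta^L$, we have
\[
g\gamma_t=g\Delta^t\wedge gx\le\Delta^{t+L}\wedge x\Delta^L=\gamma_t\Delta^L .
\]
In the same way $g\gamma_t\ge\gamma_t\Delta^{-L}$. Hence $\Delta^{-L}\le p^{-1}gp\le\Delta^L$, and the set $\cY$ of cosets met by $\gamma(p,gp)$ has at most $2L+1$ elements. By Lemma~\ref{lem:lift}\eqref{l:length}, it remains to prove that
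\begin{equation}\label{eq:goal}
\sum_{Y\in\cY}d_Y(p,gp)=O(L).
\end{equation}

\smallskip\noindent\emph{Step 2: each term is $O(L)$.} If $gY=Y$, this follows from~\eqref{eq:KL} and Theorem~\ref{thm:proj}\eqref{p:stab}. Suppose $gY\ne Y$. By Lemma~\ref{lem:lift}\eqref{l:between} for $Y$ and $g^{-1}Y$,
\[
d_Y(p,gp)\le d_Y(1,x)+d_Y(1,g)+d_Y(g,gx)+4K .
\]
By~\eqref{eq:KL}, it is therefore enough to show that one of $1,g$ is within $d_Y$-distance $O(L)$ of one of $x,gx$. If $\gamma$ misses $Y$ or $g^{-1}Y$, then $d_Y(1,x)\le K$ or $d_Y(g,gx)\le K$. Otherwise we use Corollary~\ref{cor:Behrstock}. If $\gamma$ meets $Y$ before $g^{-1}Y$, then $d_Y(x,g^{-1}Y)\le K$ and $d_Y(g,gY)\le K$, so $d_Y(g,x)\le\delta_g(Y)+4K$. For the opposite order we get $d_Y(1,gx)\le\delta_g(Y)+4K$. Finally, $\delta_g(Y)\le2KL+3K$ by~\eqref{eq:KL} and Lemma~\ref{lem:axis}\eqref{a:big} with $u=1$.

\smallskip\noindent\emph{Step 3: the sum is $O(L)$.} By Step 2 we may discard the two cosets $pH$ and $gpH$. For any other $Y\in\cY$, neither $Y$ nor $g^{-1}Y$ contains $\gamma_t$. So each of them misses one of the halves $\gamma_{\le t}$ and $\gamma_{\ge t}$ of $\gamma$. If both miss $\gamma_{\le t}$, then $d_Y(p,gp)\le d_Y(1,g)+2K$ by bounded image. If both miss $\gamma_{\ge t}$, then $d_Y(p,gp)\le d_Y(x,gx)+2K$. By Lemma~\ref{lem:sum}, the cosets of these two kinds contribute $O(L)$ to~\eqref{eq:goal}.

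For each remaining $Y$, one of $Y$ and $g^{-1}Y$ meets $\gamma$ only before time $t$, and the other meets it only after time $t$. Hence $gY\ne Y$, and bounded image gives
\[
d_Y(p,g^{-1}Y)\le K\qquad\text{and}\qquad d_Y(gp,gY)=d_{g^{-1}Y}(p,Y)\le K .
\]
So $d_Y(p,gp)\le\delta_g(Y)+4K$. Those $Y$ with $\delta_g(Y)\le3K$ contribute $O(L)$. The others lie in distinct $\langle g\rangle$-orbits, by Lemma~\ref{lem:axis}\eqref{a:one} with $u=p$. By Lemma~\ref{lem:axis}\eqref{a:big} with $u=1$, we can therefore assign to them distinct cosets $Z$ such that $\delta_g(Y)\le2d_Z(1,g)+2K$. A last application of Lemma~\ref{lem:sum} proves~\eqref{eq:goal}.
\end{proof}

\section{Conjugation in the Artin group}\label{sec:A}

We now push lifted paths from $G=A*_DH$ into $A$, and deduce the results of the introduction.

\subsection{Proof of Theorem~\ref{thm:main}}

In type $\tilde A_1$ the group $A$ is free. The reduced word for $x$ then works with $C=1$, since the displacement function of an isometry of a tree is convex. So we continue to assume $n\ge2$.

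By Theorem~\ref{thm:MS}\eqref{MS:amalgam}, there is a homomorphism $\theta\colon G\to H$ which is trivial on $A$ and satisfies
\[
\theta(y)=\prod_{i=2}^k\Delta_i^{\omega_i(y)-\omega_1(y)}\qquad\text{for }y\in H .
\]
Put $R(u)=u\,\theta(u)^{-1}$. Then $R(H)=D$, and $R(zy)=zR(y)$ for $z\in A$ and $y\in H$. So $R$ maps $AH$ to $A$ and fixes $A$ pointwise. Each $\Delta_i^{m_i}$ is central in $H$. Hence for every $u\in G$, conjugation by $\theta(u)$ agrees on $H$ with conjugation by an element of a fixed finite subset of $H$.

\begin{lemma}\label{lem:tree}
Let $z,z'\in A$ with $zD\ne z'D$. Then every path from $zH$ to $z'H$ in the Cayley graph of $(G,\Sigma)$ has an edge with both endpoints in $A$.
\end{lemma}

\begin{proof}
In the Bass--Serre tree of $A*_DH$, the vertices $zH$ and $z'H$ are distinct neighbors of the vertex $A$. So they lie in different components of the complement of that vertex. Consider an edge of the path, from $u$ to $us$. Since $s\in A\cup H$, the vertices $uH$ and $usH$ are either equal, or both adjacent to $uA=usA$. They therefore lie in the same component unless $u$ and $us$ both lie in $A$.
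\end{proof}

\begin{lemma}\label{lem:R}
For $p\in AH$ and $g\in A$, we have $|R(p)^{-1}gR(p)|=O(|p^{-1}gp|)$.
\end{lemma}

\begin{proof}
We may assume $g\ne1$. We have $R(p)^{-1}gR(p)=\theta(p)\,(p^{-1}gp)\,\theta(p)^{-1}$. Let $p\in zH$ with $z\in A$. If $gzD=zD$, then $p^{-1}gp\in H$, and conjugation by $\theta(p)$ changes its length by $O(1)$. Otherwise, by Lemma~\ref{lem:tree}, a geodesic from $p$ to $gp$ has a vertex $q\in A$. Then $\theta(p)=\theta(q^{-1}p)$ has length $O(|p^{-1}gp|)$.
\end{proof}

Now let $x\in A$, and let $1=p_0,p_1,\dots,p_l=x$ be a lifted path for $x$. Consider a subpath of length at least two whose endpoints lie in $A$ and whose other vertices do not. By Lemma~\ref{lem:tree}, its endpoints lie in the same coset of $H$. By Lemma~\ref{lem:lift}\eqref{l:on}, the whole subpath lies in that coset. Thus every $p_j$ lies in $AH$, and for each $j$, either $p_j$ and $p_{j+1}$ both lie in $A$, or $s=p_j^{-1}p_{j+1}$ lies in $P_0^{\pm1}$. In both cases the element
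\[
R(p_j)^{-1}R(p_{j+1})=\theta(p_j)\,R(s)\,\theta(p_j)^{-1}
\]
belongs to a fixed finite subset of $A$.

Spell each element of this finite set by a fixed word in the standard generators of $A$. Concatenating, we obtain a word for $x$, which has length $O(|x|)$ by Theorem~\ref{thm:G}. In particular $|x|_A=O(|x|)$ for all $x\in A$. The reverse estimate is clear, so the two word lengths on $A$ agree up to multiplicative constants. Every prefix of our word is within distance $O(1)$ of some $R(p_j)$. For $g\ne1$, the inequality in Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:G} and Lemma~\ref{lem:R}, and for $g=1$ it is trivial. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

If a path from $\bg'$ to $\bg$ in $\Gamma(\bg,\bg')$ spells $y$, then $y^{-1}\bg'y=\bg$, so $y\in\Cent(\bg,\bg')$. Conversely, let $y\in\Cent(\bg,\bg')$, and take the word for $y$ given by Theorem~\ref{thm:main}. For each of its prefixes $p$, the tuple $p^{-1}\bg'p$ is a vertex of $\Gamma(\bg,\bg')$. So this word labels a path from $\bg'$ to $\bg$, which proves (1).

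The graph $\Gamma(\bg,\bg')$ can be constructed from $\bg$ and $\bg'$, by Theorem~\ref{thm:MS}\eqref{MS:word}, and this proves (2). It has at most $(2n+3)^{CL}$ vertices, and a shortest path repeats none of them, which proves (3).

For (4), choose a spanning tree in the component of $\bg$ in $\Gamma(\bg,\bg)$. Each edge outside this tree determines a loop based at $\bg$. By (1), the elements spelled by these finitely many loops generate $\Cent(\bg,\bg)$. Any $y\in\Cent(\bg,\bg)$ is spelled by a loop of length at most $C|y|_A$, and so is a product of at most $C|y|_A$ of these generators and their inverses. Hence $\Cent(\bg,\bg)$ is undistorted. \qed

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{MST24}

\bibitem[All02]{Allcock} D.~Allcock. Braid pictures for Artin groups. \emph{Trans. Amer. Math. Soc.}, 354:3455--3474, 2002.

\bibitem[BBF15]{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara. Constructing group actions on quasi-trees and applications to mapping class groups. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 122:1--64, 2015.

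\bibitem[Beh06]{Behrstock} J.~Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. \emph{Geom. Topol.}, 10:1523--1578, 2006.

\bibitem[BS72]{BS} E.~Brieskorn and K.~Saito. Artin-Gruppen und Coxeter-Gruppen. \emph{Invent. Math.}, 17:245--271, 1972.

\bibitem[Cal22]{Calvez} M.~Calvez. Euclidean Artin--Tits groups are acylindrically hyperbolic. \emph{Groups Geom. Dyn.}, 16:963--983, 2022.

\bibitem[Car72]{Carter} R.~W. Carter. Conjugacy classes in the Weyl group. \emph{Compositio Math.}, 25:1--59, 1972.

\bibitem[CC05]{CC} R.~Charney and J.~Crisp. Automorphism groups of some affine and finite type Artin groups. \emph{Math. Res. Lett.}, 12:321--333, 2005.

\bibitem[CP03]{CP} R.~Charney and D.~Peifer. The $K(\pi,1)$-conjecture for the affine braid groups. \emph{Comment. Math. Helv.}, 78:584--600, 2003.

\bibitem[Del72]{Deligne} P.~Deligne. Les immeubles des groupes de tresses g\'en\'eralis\'es. \emph{Invent. Math.}, 17:273--302, 1972.

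\bibitem[Dig06]{DigneA} F.~Digne. Pr\'esentations duales des groupes de tresses de type affine $\tilde A$. \emph{Comment. Math. Helv.}, 81:23--47, 2006.

\bibitem[Dig12]{DigneC} F.~Digne. A Garside presentation for Artin--Tits groups of type $\tilde C_n$. \emph{Ann. Inst. Fourier}, 62:641--666, 2012.

\bibitem[Gar69]{Garside} F.~A. Garside. The braid group and other groups. \emph{Quart. J. Math. Oxford Ser. (2)}, 20:235--254, 1969.

\bibitem[GP93]{GP} M.~Geck and G.~Pfeiffer. On the irreducible characters of Hecke algebras. \emph{Adv. Math.}, 102:79--94, 1993.

\bibitem[GS91]{GS} S.~M. Gersten and H.~B. Short. Rational subgroups of biautomatic groups. \emph{Ann. of Math. (2)}, 134:125--158, 1991.

\bibitem[HN14]{HN} X.~He and S.~Nie. Minimal length elements of extended affine Weyl groups. \emph{Compos. Math.}, 150:1903--1927, 2014.

\bibitem[HO19]{HO} J.~Huang and D.~Osajda. Metric systolicity and two-dimensional Artin groups. \emph{Math. Ann.}, 374:1311--1352, 2019.

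\bibitem[KP02]{KP} R.~P. Kent IV and D.~Peifer. A geometric and algebraic description of annular braid groups. \emph{Internat. J. Algebra Comput.}, 12:85--97, 2002.

\bibitem[Kra09]{Krammer} D.~Krammer. The conjugacy problem for Coxeter groups. \emph{Groups Geom. Dyn.}, 3:71--171, 2009.

\bibitem[Mal05]{Malyutin} A.~V. Malyutin. Twist number of (closed) braids. \emph{St. Petersburg Math. J.}, 16:791--813, 2005.

\bibitem[Mar21]{Marquis} T.~Marquis. Cyclically reduced elements in Coxeter groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 54:483--502, 2021.

\bibitem[McC15]{McC} J.~McCammond. Dual euclidean Artin groups and the failure of the lattice property. \emph{J. Algebra}, 437:308--343, 2015.

\bibitem[MM00]{MM} H.~A. Masur and Y.~N. Minsky. Geometry of the complex of curves II: Hierarchical structure. \emph{Geom. Funct. Anal.}, 10:902--974, 2000.

\bibitem[MS17]{MS} J.~McCammond and R.~Sulway. Artin groups of Euclidean type. \emph{Invent. Math.}, 210:231--282, 2017.

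\bibitem[MST24]{MST} E.~Mili\'cevi\'c, P.~Schwer, and A.~Thomas. The geometry of conjugation in affine Coxeter groups, 2024. arXiv:2407.08080.

\bibitem[PS21]{PS} G.~Paolini and M.~Salvetti. Proof of the $K(\pi,1)$ conjecture for affine Artin groups. \emph{Invent. Math.}, 224:487--572, 2021.

\bibitem[SRS25]{SRS} Y.~Santos Rego and P.~Schwer. Conjugator length of locally compact groups of Euclidean isometries, 2025. arXiv:2507.01268.

\bibitem[SW00]{SW} H.~Short and B.~Wiest. Orderings of mapping class groups after Thurston. \emph{Enseign. Math. (2)}, 46:279--312, 2000.

\bibitem[Tao13]{Tao} J.~Tao. Linearly bounded conjugator property for mapping class groups. \emph{Geom. Funct. Anal.}, 23:415--466, 2013.

\end{thebibliography}

\end{document}
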